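\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\pt}{\mathrm{pt}}
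\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\title{Shifted Yangians and Virasoro operators for sheaves on projective Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a simply connected projective Calabi-Yau 3-fold. We prove that the double of the spherical Cohomological Hall algebra of points on $X$ acts on the vanishing cycle cohomology of the moduli spaces of stable sheaves of dimension at least two, whenever slope-semistability implies slope-stability. The algebra which acts is a shifted Yangian. Its shift is minus the rank, as Rap\v{c}\'ak, Soibelman, Yang and Zhao predicted in the toric case.

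We deduce that Heisenberg and Virasoro algebras act, which extends to 3-folds the theorems of Nakajima, Grojnowski and Lehn for surfaces. For sheaves on divisors of class $D$ the central charge is $D^3+c_2(X)D$, the value found by Maldacena, Strominger and Witten for an M5-brane. For ample $D$ the generating series of Donaldson-Thomas invariants is a Virasoro supercharacter. The main tool is a localization formula for the sheaf of vanishing cycles which does not assume a global potential.
\end{abstract}

\tableofcontents

\section{Introduction}

Kontsevich and Soibelman \cite{KS} proposed the Cohomological Hall algebra (COHA) as a model for the algebra of BPS states of a Calabi-Yau 3-fold $X$. One expects it to be half of a quantum group, and one expects the whole quantum group to act on the cohomology of moduli spaces of sheaves on $X$. Rap\v{c}\'ak, Soibelman, Yang and Zhao \cite{RSYZ} made this precise for toric $X$. They conjectured that the Drinfeld double of the spherical COHA acts through a shifted Yangian, whose shift is an intersection number with the cycle $N_0X+\sum N_iD_i$ carrying the sheaves. For the class of a point, which is the imaginary root, this number is $-N_0$. They proved the conjecture for the Hilbert scheme of $\C^3$ and treated further examples, by computing matrix coefficients at torus fixed points. There is now a general theory for quivers with potential \cite{COZZ}.

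For a compact Calabi-Yau 3-fold there is no quiver and no torus, and the potential is given only locally. Even the Hall product was constructed only recently \cite{KPS,Des}. In this paper we construct the other half of the action and compute the commutator of the two halves. This proves the imaginary root part of the conjecture for projective $X$. As an application we obtain the Virasoro symmetry of D4-D2-D0 states predicted in \cite{MSW}.

Throughout, $X$ is a simply connected smooth complex projective 3-fold with a trivialization of $K_X$ and an ample class $H$. We put $A=H^*(X,\Q)$ and $c_i=c_i(X)$. All brackets are super brackets, and $\Res_z$ is the coefficient of $z^{-1}$ in the expansion at infinity.

\subsection{The double of the COHA of points}

Let $\varphi$ be the Donaldson-Thomas sheaf on the stack $\fC$ of coherent sheaves on $X$, and let $\fC_k$ be the stack of sheaves of length $k$. The COHA of points is $\cH=\bigoplus_k H^*(\fC_k,\varphi)$. We have $\fC_1=X\times B\Gm$ and $\cH_1=A[u]$, where $u=c_1(\cL)$ for the tautological line bundle $\cL$. The spherical subalgebra $\SH_X$ is generated by $\cH_1$. Let $[\Delta]\in A\otimes A$ be the class of the diagonal, and put
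\[
\zeta(z)=1+\frac{2[\Delta]}{z^3+c_2z-c_3}.
\]

\begin{defn}
The shifted Yangian $Y=Y_{-r}(X)$ is generated by elements $e(a),f(a)$, linear in $a\in A[u]$, and by the mutually commuting K\"unneth components of a series
\[
\Psi(z)=z^{-r}\Big(1+\sum_{k\ge1}\Psi_kz^{-k}\Big),\qquad \Psi_k\in Y\otimes A.
\]
Put $h(a)=\Res_z\int_X a(z)\Psi(z)$. The relations are the following.
\begin{enumerate}
\item[(Y1)] The map $f$ extends to a homomorphism $\SH_X\to Y$, and $e$ extends to an anti-homomorphism.
\item[(Y2)] $\Psi(z)f(a)=f(\zeta(z-u)a)\Psi(z)$ and $e(a)\Psi(z)=\Psi(z)e(\zeta(z-u)a)$.
\item[(Y3)] $[e(a),f(b)]=h(ab)$.
\end{enumerate}
In (Y2) the first tensor factor of $\zeta$ multiplies $a$ and the second multiplies $\Psi$.
\end{defn}

This is the presentation of the shifted quotient of the Drinfeld double in \cite{RSYZ}, with $c_2$ in place of $\sigma_2$ and with $[\Delta]$ and $c_3$ in place of $\sigma_3$.

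\subsection{Moduli of stable sheaves and shifted Yangians}

Fix the Chern character $\gamma=(r,D,\ch_2,\ch_3)$ of a sheaf of dimension $d\in\{2,3\}$. The slope of a sheaf is the ratio of the second to the first coefficient of its Hilbert polynomial, so it does not depend on $\ch_3$. We assume:
\begin{equation}\label{coprime}
\text{every slope-semistable sheaf of class }\gamma-n[\pt],\ n\in\Z,\text{ is slope-stable.}
\end{equation}
This holds in rank one, where we get the Hilbert schemes of curves and points on $X$. It holds if $r$ is prime to $DH^2$. For $r=0$ it holds if all divisors of class $D$ are integral, and also for arbitrary $D$ under the analogous coprimality condition on the slope.

Let $M_n$ be the projective moduli space of these sheaves of class $\gamma-n[\pt]$. It is empty for $n\ll0$. Put
\[
V=\bigoplus_nV_n,\qquad V_n=H^*(M_n,\varphi).
\]
The Euler characteristic of $V_n$ is the Donaldson-Thomas invariant $DT_n$ \cite{Be}. Let $\ch(\cE)\in H^*(M_n\times X)$ be the Chern character of the universal sheaf, normalized as in \S\ref{sec:operators}.

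\begin{thm}\label{thm:yangian}
The algebra $Y_{-r}(X)$ acts on $V$. The operator $f(a):V_{n+1}\to V_n$ is Hall multiplication by $a$. The operator $e(a):V_n\to V_{n+1}$ is its Poincar\'e adjoint, up to a sign on each connected component. The series $\Psi(z)$ acts by multiplication by
\begin{equation}\label{Psi}
z^{-r}\exp\Big(\sum_{k\ge1}(k-1)!\,\ch_k(\cE)z^{-k}\Big).
\end{equation}
\end{thm}

In terms of the Chern roots of $\cE$, the series \eqref{Psi} is $\prod(z-x_i)^{-1}$. The case $r=1$ is the analogue, for every projective $X$ and every curve class, of the theorem of \cite{RSYZ} on the Hilbert scheme of $\C^3$.

\subsection{Divisors and the Virasoro algebra}

Write $c_1(\cE)=D+\theta$ with $\theta\in H^2(M_n)$. The class $\theta$ commutes with the action.

\begin{thm}\label{thm:virasoro}
There are explicit elements $L_n$ and $p_n(\alpha)$ of $Y_{-r}(X)$, for $n\in\Z$ and $\alpha\in A$, which satisfy on $V$ the relations
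\begin{align*}
[p_m(\alpha),p_n(\beta)]&=-m\,\delta_{m+n,0}\int_X(D+\theta)\alpha\beta,\\
[L_m,p_n(\alpha)]&=-n\,p_{m+n}(\alpha),\\
[L_m,L_n]&=(m-n)L_{m+n}+\frac{c}{12}(m^3-m)\delta_{m+n,0},\qquad c=D^3+c_2D.
\end{align*}
\end{thm}

The main case is $r=0$. No smoothness, reducedness or rigidity of the divisors is assumed. Maldacena, Strominger and Witten \cite{MSW} argued that these states belong to a two-dimensional conformal field theory of left central charge $D^3+c_2D$, and derived the entropy of the corresponding black holes from this number.

Suppose that $r=0$ and that $D$ is ample, so that $D:H^2(X)\to H^4(X)$ is invertible. The series which S-duality predicts to be (mock) modular \cite{GSY} is
\[
Z(q)=\sum_nDT_n\,q^{\varepsilon_n},\qquad
\varepsilon_n=\tfrac12\ch_2\cdot D^{-1}\ch_2-(\ch_3-n)-\tfrac1{24}c_2D.
\]

\begin{cor}\label{cor:character}
Let $b=b_2(X)$. There is a graded subspace $V'\subset V$ with a Virasoro action $L'_n$ of central charge $c'=c-b-2$ such that the Poincar\'e polynomials satisfy
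\[
\sum_nP_t(V_n)q^n=\frac{\sum_nP_t(V'_n)q^n}{\prod_{k\ge1}(1-t^{-2}q^k)(1-q^k)^b(1-t^2q^k)},
\]
and $Z(q)=\eta(q)^{-b-2}\str_{V'}q^{L'_0-c'/24}$, where $\eta$ is the Dedekind function.
\end{cor}

In particular the fractional exponents $\varepsilon_n$ are forced by the algebra. We do not prove that $Z$ is modular.

\subsection{Relation to earlier work}

For surfaces, the Heisenberg action is due to Nakajima \cite{Na}, Grojnowski \cite{Gr} and Baranovsky \cite{Ba}, and the Virasoro action to Lehn \cite{Le}. The doubles of the Hall algebras of points act by \cite{Ne,MMSV}. In dimension three, actions of shifted Yangians have been obtained for quivers with potential \cite{RSYZ,BR,COZZ}. Hecke operators on the BPS cohomology of $S\times\C$, with $S$ a symplectic surface, are constructed in \cite{DHKSV}.

Several ideas in our proofs come from elsewhere. The compatibility of the Hall product with a localized coproduct is known for quivers \cite{D1,JKL}, and Proposition \ref{prp:mackey} is a global statement of this kind. The formulas for $L_{\pm2}$ follow those for the affine Yangian of $\mathfrak{gl}(1)$ in \cite{Pr,GGLP}, and our value of $c$ is the integral over $X$ of Proch\'azka's expression for the central charge. Davison \cite{D3} used degree bounds to determine the relations in the COHA of $\C^3$. The idea of working with the space of all critical charts, up to quadratic forms, is that of Hennion, Holstein and Robalo \cite{HHR}.

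\subsection*{Contents of the paper}

In \S\ref{sec:coha} we recall the Hall product, state the localization formula, and study commutators in the COHA of points. Theorem \ref{thm:yangian} is proved in \S\ref{sec:action}. Theorem \ref{thm:virasoro} and Corollary \ref{cor:character} are proved in \S\ref{sec:vir}. In \S\ref{sec:expect} we list what is not covered. The localization formula is proved in Appendix \ref{app}.

\section{The COHA of a projective Calabi-Yau 3-fold}\label{sec:coha}

\subsection{Vanishing cycles and the Hall product}

Coefficients are rational. We usually omit cohomological shifts, and we write $\varphi$ also for its pullbacks. The symbol $\pm$ denotes a locally constant sign. A class of degree $i$ in $V_n$ is given the parity $i+rn$, so that $e(a)$ and $f(a)$ have the parity of $a$. Koszul signs are left implicit.

We use the following results.

\medskip
(F1) \cite{J,BBDJS,BBBJ,JU}. The stack $\fC$ is d-critical and has an orientation compatible with direct sums. It carries a self-dual perverse sheaf $\varphi$. If $Q\to\fC$ is smooth and $Q=\Crit(W)\subset U$ is a critical chart, then $\varphi|_Q$ is $\varphi_W\Q_U$ twisted by a local system with monodromy $\pm1$. The self-duality is induced by that of $\varphi_W$. Up to sign, it is compatible with smooth pullback and with products (see also \cite{KKPS}).

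\medskip
(F2) \cite[Theorem B]{KPS}, \cite{Des}. On the stack of exact sequences $0\to E_2\to E\to E_1\to0$ put $\gr=(E_1,E_2)$ and $\ev=E$. There is an \emph{integral isomorphism} $\varphi\boxtimes\varphi\cong\gr_*\ev^!\varphi$. The two ways of composing it for a three-step filtration agree up to a locally constant sign. The Hall product $x*y$ is this isomorphism followed by $\ev_*$. We write the quotient on the left.

\medskip
For $m\gg0$, a bounded open substack of $\fC$ with fixed Chern character has a \emph{presentation} $[R/G]$. Here $R$ is the quasi-projective scheme of sheaves with a basis of $H^0(E(m))$, and $G=\GL_N$. Let $\lambda$ be a cocharacter of $G$ with two weights, with centralizer $G_\lambda$ and parabolic subgroup $P_\lambda$. Superscripts $+$ and $-$ denote the parts of positive and negative weight. Let $F\subset R^\lambda$ parametrize the sums $E_1\oplus E_2$ with given Chern characters, and let
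\[
F\xrightarrow{\ i\ }Y\xrightarrow{\ j\ }R
\]
be its attracting set, which is locally closed. Then $[Y/P_\lambda]$ is open in the stack of exact sequences. Let $\varphi_F$ be the pullback of $\varphi\boxtimes\varphi$. Since $Y$ contracts to $F$, the integral isomorphism reads
\begin{equation}\label{integral}
\varphi_F\cong i^*j^!\varphi,\qquad H^*_{G_\lambda}(F,\varphi_F)\cong H^*_{P_\lambda}(Y,j^!\varphi).
\end{equation}
The map $\ev_*$ is $j_*$ followed by integration over $G/P_\lambda$.

\medskip
(F3) By its construction in \cite{KPS,Des}, the isomorphism \eqref{integral} is compatible with pullback along equivariant smooth maps. In an equivariant critical chart it is obtained, up to sign, by applying $\varphi_W$ to the corresponding isomorphism for $\Q_U$.

\subsection{The localization formula}

Suppose that $G_\lambda=G'\times\Gm$, where $\lambda$ is an isomorphism onto the second factor, and let $t$ be the equivariant parameter of that factor. To \emph{localize} means to invert the elements of $H^*_{G_\lambda}(\pt)$ which are monic in $t$. The isomorphism \eqref{integral} and its Verdier dual give maps
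\begin{equation}\label{twomaps}
\varphi_F\cong i^*j^!\varphi\to\varphi|_F,\qquad \varphi_F\cong i^!j^*\varphi\to\varphi|_F.
\end{equation}
Their cones are restrictions of direct images from subschemes without $\lambda$-fixed points. Some monic element vanishes in the equivariant cohomology of such a subscheme, and so it kills the cones.

Divide the first map by the Euler class $\eu(\fg^-)$ and the second by $\eu(\fg^+)$. We obtain isomorphisms
\[
\cI_\lambda,\ \cJ_\lambda:\ H^*_{G_\lambda}(F,\varphi_F)_{loc}\longrightarrow H^*_{G_\lambda}(F,\varphi|_F)_{loc}.
\]
The source embeds in $H^*_{G'}(F,\varphi_F)((t^{-1}))$. Let $\bT=R\Hom(\cE,\cE)[1]$ be the tangent complex, so that $\bT^-=R\Hom(\cE_2,\cE_1)[1]$ on $F$.

\begin{thm}\label{thm:loc}
Suppose that $[F/G_\lambda]$ is a $\Gm^2$-gerbe over a projective scheme. Then
\[
\cI_\lambda=\pm\cJ_\lambda\circ\eu(\bT^-),\qquad \cI_{\lambda^{-1}}=\pm\cJ_\lambda.
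\]
\end{thm}

The formula involves maps of positive degree between perverse sheaves, so it cannot be checked locally. We prove it in Appendix \ref{app}.

If $E_1$ has length one, then $[\bT^-]=-[\cE_2^\vee\otimes\cL]$. Hence $\eu(\bT^-)$ is the series $\Psi(u)$ of \eqref{Psi} for the sheaf $\cE_2$. Here $t=u+mH$, so the expansions in $t^{-1}$ and in $u^{-1}$ agree.

For the universal sheaf $\cO_\Delta\otimes\cL$ on $\fC_1\times X$, the series \eqref{Psi} equals $\zeta(z-u)$. Indeed, as $c_1=0$, the Koszul complex gives the factor
\[
\frac{w^3+c_2w+c_3}{w^3+c_2w-c_3}=1+\frac{2c_3}{w^3+c_2w-c_3},\qquad w=z-u,
\]
and Riemann-Roch without denominators replaces $c_3$ in the numerator by $[\Delta]$.

\subsection{COHA of points}

Since $X$ is simply connected, $\varphi|_{\fC_1}\cong\Q[2]$. The stacks $\fC_k$ are connected. We choose the sign of the integral isomorphism on $\fC_k\times\fC_l$ so that it agrees with the iterated one on $\fC_1^{k+l}$. Then $\cH$ is associative.

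Let $\cA_k$ be the direct image of $\varphi$ under $\fC_k\to S^kX$, and let $\Delta_k:X\to S^kX$ be the small diagonal. Choose analytic coordinates on a ball in which the volume form is standard. Over this ball, $\fC_k$ is identified as a d-critical stack with an open part of the stack for $\C^3$ \cite{RS}. The orientation is unique there, because this open part contracts to $B\GL_k$. By \cite[Theorem A]{DM} and \cite[Theorem 5.1]{D2}, over the ball there is an isomorphism
\begin{equation}\label{pbw}
\bigoplus_{k\ge0}\cA_k\cong\Sym\Big(\bigoplus_{k\ge1}\Delta_{k*}\Q[2]\otimes\Q[u]\Big),\qquad\deg u=2.
\end{equation}

\begin{lmm}\label{lmm:comm}
Over the locus of disjoint supports in $\fC_k\times\fC_l$, the integral isomorphisms for the two orders of the factors agree.
\end{lmm}

{\it Proof.} On this locus the direct sum map is \'etale, and both are isomorphisms $\varphi\boxtimes\varphi\to\oplus^*\varphi$. By (F3) they agree up to a sign, which is constant because the locus is connected. We compute it at $k+l$ distinct points of a ball. By \eqref{pbw}, $\varphi$ is a trivial local system of rank one on the locus of such points. The iterated product trivializes its pullback to the connected space of ordered configurations. This trivialization is therefore invariant under permutations, and the sign is $+1$. $\blacksquare$

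\medskip
Present $\fC_2$ as $[R_2/\GL_2]$. Let $\mu$ and $\lambda$ be the cocharacters for which the first, respectively the second, point is the quotient. Let $u$ and $u'$ be the variables of these two points.

\begin{lmm}\label{lmm:two}
On $X\times X\subset R_2$ we have $\cI_\mu=\cI_\lambda\circ\zeta(u-u')$.
\end{lmm}

{\it Proof.} On $R_2$ the cocharacter $\lambda$ acts as $\mu^{-1}$. So Theorem \ref{thm:loc} gives the formula up to a constant sign. Off the diagonal $\zeta=1$, and $\cI_\mu,\cI_\lambda$ are the two isomorphisms of Lemma \ref{lmm:comm}. Hence the sign is $+1$. $\blacksquare$

\medskip
Put $\cP_k^i=H^i(X,\Delta_k^!\cA_k)$. For $x\in\cP_k^i$ and $\alpha\in A$, let $x(\alpha)\in\cH_k$ be the image of $\alpha x$. Note that $\cP_1^*=\cH_1$, and that $u^i$ has degree $2i-2$.

\begin{prp}\label{prp:local}
\begin{enumerate}
\item For $x\in\cP_k^i$ and $y\in\cP_l^{i'}$ of even degrees there is $z\in\cP_{k+l}^{i+i'}$ such that $[x(\alpha),y(\beta)]=z(\alpha\beta)$ for all $\alpha,\beta$.
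\item We have $\cP_k^i=0$ for $i<-2$, and $\dim\cP_k^{-2}\le1$. If $0\neq\mathsf p\in\cP_k^{-2}$, then $H^2(X)\mathsf p$ has codimension at most one in $\cP_k^0$.
\end{enumerate}
\end{prp}

{\it Proof.} (1) Let $\iota:X\times X\to S^{k+l}X$ send $(p,q)$ to $kp+lq$. The Hall product is defined relative to the symmetric powers of $X$. So the two products of $x$ and $y$ are classes in $H^*(X\times X,\iota^!\cA_{k+l})$. They agree off the diagonal by Lemma \ref{lmm:comm}. Hence their difference comes from a class $z$ with support on the diagonal. Now multiply by $\alpha\otimes\beta$.

(2) A summand of \eqref{pbw} with $s$ factors is a summand of a finite direct image of $\Q_{X^s}[2s]\otimes\Q[u_1,\dots,u_s]$. Its $!$-restriction to the small diagonal starts in degree $-2s+6(s-1)$, which is at least $2$ for $s\ge2$. So in degrees at most $1$, the complex $\Delta_k^!\cA_k$ has only two cohomology sheaves. They are local systems of rank one, in degrees $-2$ and $0$. A nonzero $\mathsf p$ trivializes the first of them. The hypercohomology spectral sequence gives the claim. $\blacksquare$

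\section{Moduli of stable sheaves and shifted Yangians}\label{sec:action}

In this section we prove Theorem \ref{thm:yangian}.

\subsection{Raising and lowering operators}\label{sec:operators}

Let $\fM_n$ be the stack of stable sheaves of class $\gamma-n[\pt]$. Let $\fN_n^k$ be the stack of sheaves of this class whose maximal zero-dimensional subsheaf has length at most $k$ and has slope-stable quotient. These are bounded open substacks of $\fC$, and $\fN_n^0=\fM_n$. Two pure sheaves which differ by a sheaf of finite length are slope-stable simultaneously.

Consider the line bundle
\[
\Lambda=\det R\Gamma\big(X,\cE\otimes(\cO-\cO(-H))^d\big).
\]
Scalars act on it with a nonzero weight which is independent of $n$. It is trivial on $\fC_1$, because $d\ge2$. The associated $\Gm$-torsor $\widehat\fM_n\to\fM_n$ is a proper Deligne-Mumford stack with coarse space $M_n$. Thus
\[
V_n=H^*(\widehat\fM_n,\varphi)=H^*(\fM_n,\varphi)/c_1(\Lambda).
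\]
We take the universal sheaf and the Poincar\'e pairing on $\widehat\fM_n$. The pairing is perfect.

A subsheaf of colength one in a sheaf of $\fM_n$ lies in $\fM_{n+1}$. Hence $v\mapsto a*v$ maps $H^*(\fM_{n+1},\varphi)$ to $H^*(\fM_n,\varphi)$. It commutes with $c_1(\Lambda)$, so it induces $f(a):V_{n+1}\to V_n$. In the same way it maps $H^*(\fN^1_{n+1},\varphi)$ to $H^*(\fN^1_n,\varphi)$.

Take a presentation of $\fN_n^1$, and let $\lambda$ be the cocharacter which splits off a quotient of length one. Then $[F/G_\lambda]=\fC_1\times\fM_{n+1}$. For $w\in H^*(\fN_n^1,\varphi)$ put
\[
\sr(w)=\cI_\lambda^{-1}(w|_F)\in A\otimes H^*(\fM_{n+1},\varphi)((u^{-1})).
\]

\begin{lmm}
The restriction $H^*(\fN^1_n,\varphi)\to H^*(\fM_n,\varphi)$ is surjective.
\end{lmm}

{\it Proof.} A sheaf in the complement of $\fM_n$ has a unique subsheaf of length one. So the stack of filtrations for $\lambda^{-1}$ maps to this complement by a representable proper bijection. By \eqref{integral}, the cohomology with supports in the complement is $H^*_{G_\lambda}(F,\varphi_F)$. Its map to $H^*(\fN_n^1,\varphi)$, followed by restriction to $F$, is $\cI_{\lambda^{-1}}$, again by the uniqueness of the subsheaf. This composite is injective. Therefore the long exact sequence of cohomology with supports breaks into short ones. $\blacksquare$

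\medskip
For $w\in V_n$, choose a lift $\tilde w\in H^*(\fN_n^1,\varphi)$ and put
\begin{equation}\label{defe}
e(a)w=\Res_u\int_Xa\,\Psi(u)\,\sr(\tilde w)\ \in V_{n+1}.
\end{equation}

\begin{prp}\label{prp:adjoint}
We have $\langle f(a)v,w\rangle=\pm\langle v,e(a)w\rangle$, with a sign which is locally constant on $M_{n+1}$. In particular \eqref{defe} does not depend on the lift.
\end{prp}

{\it Proof.} Pull everything back to the torsor of $\Lambda$. Let $C\to\fC_1\times\widehat\fM_{n+1}$ be the stack of extensions. For pure $E$ we have $\Hom(\cO_x,E)=0$. So $C$ is a cone with fibres $\Ext^1(\cO_x,E)$, and it is closed in a vector bundle $\mathcal V\otimes\cL^{-1}$. An extension is pure exactly when it does not split, so $\ev^{-1}(\widehat\fM_n)=C\setminus0$.

Let $\xi\in H^*(C,\ev^!\varphi)$ correspond to $a\otimes v$, and put $\kappa=\xi\cup\ev^*\tilde w\in H^{BM}_*(C)$. By the projection formula,
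\[
\langle f(a)v,w\rangle=\int_{C\setminus0}\kappa.
\]
After localization $\kappa=\sigma_*\kappa_0$, where $\sigma$ is the zero section, and
\[
\int_{C\setminus0}\kappa=\pm\Res_u\int_{X\times\widehat\fM_{n+1}}\kappa_0.
\]
Indeed, by pushing forward we may replace $C$ by $\mathcal V\otimes\cL^{-1}$, where this is the projective bundle formula.

To find $\kappa_0$, pull back along the affine bundle $[Y/G_\lambda]\to C$. The preimage of the zero section is $\fg^+\times F$, so $\sigma_*\kappa_0$ pulls back to $i_*(\kappa_0/\eu(\fg^+))$. By the definition of $\cJ_\lambda$,
\[
j^*\tilde w=i_*\big(\cJ_\lambda^{-1}(\tilde w|_F)/\eu(\fg^+)\big).
\]
The two isomorphisms in \eqref{twomaps} are dual to each other. So the projection formula gives $\kappa_0=\pm(a\otimes v)\cup\cJ_\lambda^{-1}(\tilde w|_F)$. Finally $\cJ_\lambda^{-1}(\tilde w|_F)=\pm\Psi(u)\sr(\tilde w)$ by Theorem \ref{thm:loc}. $\blacksquare$

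\medskip
The presentation uses an integer $m$, large in terms of $n$. By the proposition, the operators $e(a)$ on $V_n$ depend on $m$ only through finitely many signs. We pass to a diagonal subsequence of values of $m$ for which they are eventually constant on each $V_n$. This defines $e(a)$ on $V$.

\subsection{Checking the relations of the shifted Yangian}

\subsubsection{Checking the relations (Y1) and (Y2)}

By (F2),
\[
f(a_1)\cdots f(a_k)v=\pm(a_1*\cdots*a_k)*v,
\]
where the sign depends only on $k$ and on the connected component supporting $v$. Hence the operators $f(a)$ satisfy all the relations of $\SH_X$.

For $e$ we must control the signs in Proposition \ref{prp:adjoint}. The space of pairs $E\subset E'$ of colength one, with $E'\in M_n$, is proper over $M_n$. Its fibre is the projectivization of the sheaf $E'$. This is connected, since a stable sheaf has connected support. So each component of $M_n$ is linked to exactly one component of $M_{n+1}$. Therefore, on a given component of $M_n$, the operator $e(a_k)\cdots e(a_1)$ is the adjoint of $f(a_1)\cdots f(a_k)$ up to a sign independent of the $a_i$. This proves (Y1).

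On the stack of extensions we have $[\cE']=[\cE]+[\cO_\Delta\otimes\cL]$. The series \eqref{Psi} is multiplicative, so the projection formula gives (Y2) for $f$. Taking adjoints gives it for $e$.

\subsubsection{Checking the relation (Y3)}

\begin{prp}\label{prp:mackey}
For $a\in A[u]$ and $v\in H^*(\fN^1_{n+1},\varphi)$ we have
\[
\sr(a*v)=a\otimes v|_{\fM_{n+1}}+\big(\zeta(u-u')^{-1}a(u')\big)*\sr(v).
\]
In the last term the Hall product is taken in the point with variable $u'$, and $\zeta^{-1}$ is expanded at $u=\infty$.
\end{prp}

{\it Proof.} Let $R,R',R''$ present $\fN_n^2$, $\fN^1_{n+1}$ and $\fM_{n+2}$, with the same $m$. Let $\lambda$ and $\mu$ scale the last and the next to last basis vector, so that each splits off a quotient of length one. Their points have variables $u'$ and $u$. They are conjugate under a transposition $s\in\GL_2\subset G$. We have
\[
F_\lambda\cong F_\mu\cong X\times R',\qquad F_{\lambda\mu}:=F_\lambda\cap F_\mu=X\times X\times R''.
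\]
We compute the product using $\lambda$ and the map $\sr$ using $\mu$. Primes on $\cI$, $\fg$ and $j$ refer to the same constructions for $R'$.

\emph{Step 1.} Localize in both directions. We claim that on $F_{\lambda\mu}$
\begin{equation}\label{exchange}
\cI_\mu\cI'_\lambda=\cI_\lambda\cI'_\mu\circ\zeta(u-u').
\end{equation}
The cocharacter $\nu=\lambda\mu$ has the fixed component $R_2\times R''$. By (F2),
\[
\cI_\lambda\cI'_\mu=\epsilon\,\cI_\nu(\cI^{R_2}_\lambda\boxtimes1)
\]
for a locally constant sign $\epsilon$ on $F_{\lambda\mu}$. The map $\cI_\nu$ is $\GL_2$-equivariant. The sign $\epsilon$ is $s$-invariant because $X\times X$ is connected. So conjugation by $s$ gives $\cI_\mu\cI'_\lambda=\epsilon\,\cI_\nu(\cI_\mu^{R_2}\boxtimes1)$, with the same sign. Now \eqref{exchange} follows from Lemma \ref{lmm:two}.

\emph{Step 2.} Let $\xi\in H^*_{P_\lambda}(Y_\lambda,j^!\varphi)$ correspond to $a\otimes v$. Over $\fN^1_n$ we have $a*v=\int_{G/P_\lambda}j_*\xi$. Restrict this to the part of $F_\mu$ lying over $\fN_n^1$, and apply localization for $\mu$ on the projective space $G/P_\lambda$. Its fixed locus consists of the point $sP_\lambda$ and the hyperplane $\Pi=G_\mu/(G_\mu\cap P_\lambda)$. The normal bundle of $\Pi$ has Euler class $\mathsf n=\eu(\fg_\lambda^-)/\eu(\fg'^{\,-}_\lambda)$. We get
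\[
(a*v)|_{F_\mu}=\cI_\mu(a\otimes v)+\int_\Pi j'_*\big(\xi|_{F_\mu}/\mathsf n\big).
\]
Here $\xi|_{F_\mu}$ is a class with coefficients in $\varphi|_{F_\mu}$ and with supports in $Y_\lambda\cap F_\mu$, which is the attracting set of $F_{\lambda\mu}$ in $F_\mu$.

\emph{Step 3.} The cone of $\varphi_{F_\mu}\to\varphi|_{F_\mu}$ is killed by localization for $\mu$. So $\cI_\mu$ is an isomorphism also on cohomology with these supports, and we can write
\begin{equation}\label{xiprime}
\xi|_{F_\mu}/\mathsf n=\cI_\mu(\xi').
\end{equation}
By \eqref{integral} for $R'$, the class $\xi'$ corresponds to a $\mu$-localized class $y$ on $F_{\lambda\mu}$. The integral over $\Pi$ in Step 2 is then $\cI_\mu$ of the Hall product of $y$ in the variable $u'$.

To find $y$, forget the supports in \eqref{xiprime}, restrict to $F_{\lambda\mu}$, and divide by $\eu(\fg'^{\,-}_\lambda)$. This gives
\[
\cI_\mu\cI'_\lambda(y)=\cI_\lambda\big((a\otimes v)|_{F_{\lambda\mu}}\big)=\cI_\lambda\cI'_\mu\big(a\otimes\sr(v)\big).
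\]
By \eqref{exchange}, $y=\zeta(u-u')^{-1}a\otimes\sr(v)$ after localizing in both directions. The module $H^*(\fC_1^2\times\fM_{n+2},\varphi)$ is a polynomial module in the two equivariant parameters. So the second localization is injective, and the equality holds before it. Applying $\cI_\mu^{-1}$ to the formula of Step 2 finishes the proof. $\blacksquare$

\medskip
Multiply the formula of the proposition by $b\,\Psi(u)$. By (Y2) for $f$, moving $\Psi(u)$ inside the Hall product cancels the factor $\zeta^{-1}$. Applying $\Res_u\int_X$, we obtain $[e(b),f(a)]=h(ba)$. This is (Y3), and Theorem \ref{thm:yangian} is proved.

\section{The Heisenberg and Virasoro algebras}\label{sec:vir}

In this section we prove Theorem \ref{thm:virasoro} and Corollary \ref{cor:character}.

\subsection{The operators}

The map $a\mapsto u^ra$ extends to an endomorphism of $\SH_X$. On $\cH_k$ it is multiplication by the $r$-th power of the top Chern class of the tautological bundle. So $e(u^ra)$, $f(a)$ and $z^r\Psi(z)$ satisfy the relations of $Y_0(X)$, and we may assume that the shift is zero. These relations are preserved by the anti-automorphism which exchanges $e$ and $f$ and fixes $\Psi$. We call it the \emph{symmetry}.

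Since $\zeta(z)=1+O(z^{-3})$, the K\"unneth components of $\Psi_1=D+\theta$ and of $\Psi_2$ are central. We extend $e,f,h$ linearly over them. For $\beta\in A$ and $k\le4$, the relation (Y2) gives
\begin{equation}\label{hf}
[h(u^k\beta),f(a)]=2f(\beta\pi_ka),\qquad
\pi_k=\Res_z\frac{z^k\Psi(z)}{(z-u)^3+c_2(z-u)-c_3}.
\end{equation}
Explicitly,
\[
\pi_0=\pi_1=0,\qquad\pi_2=1,\qquad\pi_3=3u+\Psi_1,\qquad\pi_4=6u^2+3u\Psi_1+\Psi_2-c_2.
\]
Define
\begin{gather*}
p_0(\alpha)=-h(u\alpha),\qquad p_1(\alpha)=f(\alpha),\qquad p_{n+1}(\alpha)=-\tfrac1n[L_1,p_n(\alpha)]\quad(n\ge1),\\
L_0=-\tfrac12h(u^2),\qquad L_1=f(u),\qquad L_2=\tfrac12[f(1),f(u^2)]-\tfrac12[f(\Psi_1),f(u)],\\
L_{n+1}=-\tfrac1{n-1}[L_1,L_n]\quad(n\ge2).
\end{gather*}
Let $p_{-n}(\alpha)$ and $L_{-n}$ be the images of these elements under the symmetry. The elements $p_0(\alpha)$ are central. By \eqref{hf} we have $[L_0,f(a)]=-f(a)$, and by the symmetry $[L_0,e(a)]=e(a)$. This gives all the relations involving $p_0$ or $L_0$.

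\subsection{Checking the relations}

\subsubsection{Relations between the generators}\label{sec:gen}

The relation (Y3) gives
\[
[p_1(\alpha),p_{-1}(\beta)]=-\int_X\Psi_1\alpha\beta,\qquad
[L_1,p_{-1}(\beta)]=p_0(\beta),\qquad[L_1,L_{-1}]=2L_0.
\]
By (Y3), \eqref{hf} and the Jacobi identity, for $k\le2$ we have
\[
[L_2,e(u^k\beta)]=f\big(\beta(\pi_{k+2}-u^2\pi_k-\Psi_1\pi_{k+1}+u\Psi_1\pi_k)\big).
\]
For $k=0,1,2$ this reads
\[
[L_2,p_{-1}(\beta)]=p_1(\beta),\qquad[L_2,L_{-1}]=3L_1,\qquad[L_2,e(u^2)]=f(\omega),
\]
where $\omega=5u^2+u\Psi_1+\Psi_2-c_2-\Psi_1^2$. Since $L_{-2}=\frac12[e(u^2),e(1)]-\frac12[e(u),e(\Psi_1)]$, we obtain
\begin{align*}
2[L_2,L_{-2}]&=[f(\omega),e(1)]+[e(u^2),f(1)]-3[f(u),e(\Psi_1)]-[e(u),f(\Psi_1)]\\
&=h\big(-4u^2+u\Psi_1-\Psi_2+c_2+\Psi_1^2\big).
\end{align*}
Now $h(u\Psi_1)=\int_X\Psi_1\Psi_2=h(\Psi_2)$. Also $h(c_2+\Psi_1^2)=\int_X(c_2\Psi_1+\Psi_1^3)=c$. Hence
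\[
[L_2,L_{-2}]=4L_0+c/2.
\]
Together with the symmetry, this gives the required brackets of $p_1(\alpha),L_1,L_2$ with $p_{-1}(\beta),L_{-1},L_{-2}$. By induction from the definitions it also gives
\begin{equation}\label{lower}
[L_{-1},p_n(\alpha)]=-n\,p_{n-1}(\alpha),\qquad[L_{-1},L_n]=-(n+1)L_{n-1}\qquad(n\ge0).
\end{equation}

\subsubsection{Relations between the positive modes}

By (Y2), the coefficients of $[\log\Psi(z),f(1)]=f(\log\zeta(z-u))$ span all the $f(a)$. So if $f(1)=0$ on $V$, all the positive modes vanish and there is nothing to prove. Assume that $f(1)\ne0$. Then $L_0\ne0$, and hence $L_{-1}\ne0$.

Let $n\ge1$. By (Y1) and Proposition \ref{prp:local}(1), there are $\mathsf p_n\in\cP_n^{-2}$ and $\ell_n\in\cP_n^0$ with the following properties. The operator $p_n(\alpha)$ is the image of $\mathsf p_n(\alpha)\in\SH_X$. The operator $L_n$ is the image of $\ell_n(1)\in\SH_X$ plus a rational multiple of $\theta p_n(1)$.

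Let $\Sigma_n$ be the space of operators $xL_n+p_n(\kappa)$ with $x\in\Q$ and $\kappa\in H^2(X)\oplus\Q\theta$. Suppose that such an operator commutes with $L_{-1}$, and that $n\ge2$. Applying $(\ad L_{-1})^{n+1}$ and using \eqref{lower}, we get $xL_{-1}=0$, so $x=0$. Applying $(\ad L_{-1})^{n-1}$, we then get $p_1(\kappa)=0$, so $p_n(\kappa)=0$. Thus $\ad L_{-1}$ is injective on $\Sigma_n$, and $L_n$ is not of the form $p_n(\kappa)$. In the same way $p_n(1)\ne0$ for all $n\ge1$.

By Proposition \ref{prp:local}(2) it follows that
\[
\cP_n^{-4}=0,\qquad\cP_n^{-2}=\Q\mathsf p_n,\qquad\cP_n^0=\Q\ell_n+H^2(X)\mathsf p_n.
\]
So for $m,n\ge1$, Proposition \ref{prp:local}(1) gives
\[
[p_m(\alpha),p_n(\beta)]=0,\qquad[L_m,p_n(\alpha)]=x_{m,n}\,p_{m+n}(\alpha),\qquad[L_m,L_n]\in\Sigma_{m+n},
\]
with $x_{m,n}\in\Q$ independent of $\alpha$.

We finish by induction on $m+n$. By \eqref{lower} and the induction hypothesis, $\ad L_{-1}$ sends $[L_m,p_n(1)]+np_{m+n}(1)$ to $p_{m+n-1}(1)$ multiplied by
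\[
n(m+1)+n(n-1)-n(m+n)=0.
\]
Hence $x_{m,n}=-n$. Likewise it sends $[L_m,L_n]-(m-n)L_{m+n}$ to $L_{m+n-1}$ multiplied by
\[
-(m+1)(m-n-1)-(n+1)(m-n+1)+(m-n)(m+n+1)=0.
\]
By injectivity on $\Sigma_{m+n}$ we get $[L_m,L_n]=(m-n)L_{m+n}$. The same argument with $e$ and $f$ exchanged proves the relations between the negative modes.

\subsubsection{The remaining relations}

Let $\mathfrak v$ be the abstract Lie superalgebra with the relations of Theorem \ref{thm:virasoro}. We have a linear map from $\mathfrak v$ to the operators on $V$. It preserves brackets on $\mathfrak v_{\ge0}$ and on $\mathfrak v_{\le0}$. The subalgebra $\mathfrak v_{>0}$ is generated by $p_1(\alpha),L_1,L_2$, and similarly for $\mathfrak v_{<0}$.

We show that the map preserves $[x,y]$ for $x\in\mathfrak v_m$ and $y\in\mathfrak v_{-n}$, with $m,n>0$, by induction on $m+n$. If $x$ and $y$ are both generators, this was done in \S\ref{sec:gen}. Otherwise we may assume that $x=[x',x'']$ with $x',x''$ of positive degree. By the Jacobi identity, $[x,y]=[x',[x'',y]]\mp[x'',[x',y]]$. Each bracket on the right either is taken in $\mathfrak v_{\ge0}$ or is covered by the induction hypothesis. This proves Theorem \ref{thm:virasoro}. $\blacksquare$

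\subsection{The character}

{\it Proof of Corollary \ref{cor:character}.} Put $A'=H^0(X)\oplus H^2(X)\oplus\Q D^2$, with the form $-\int_X(D+\theta)\alpha\beta$. Modulo $\theta$ it is nondegenerate, by the hard Lefschetz theorem. The class $\theta$ occurs only in the pairing of $H^2(X)$ with $D^2$. So the Gram matrix is invertible over $\Q[\theta]$. Outside the row and the column of $1$, its inverse has only the $H^2\times H^2$ block, which is the inverse of $-\int_XD\alpha\beta$.

Thus the $p_n(\alpha)$ with $\alpha\in A'$ and $n\ne0$ generate a nondegenerate Heisenberg algebra of rank $b+2$. Since $V_n=0$ for $n\ll0$, the space $V$ is the tensor product of the Fock space with the common kernel $V'$ of the positive modes. The operator $p_{-n}(\alpha)$ has degree $\deg\alpha-2$. This gives the first formula.

Subtract from $L_n$ the Sugawara operators of this Heisenberg algebra, with the central zero modes $p_0(\alpha)$ included. By the coset construction, the differences $L'_n$ preserve $V'$ and form a Virasoro algebra of central charge $c-b-2$.

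By \eqref{Psi},
\[
\Psi_2=\ch_2(\cE)+\tfrac12\Psi_1^2,\qquad\Psi_3=2\ch_3(\cE)+\Psi_1\ch_2(\cE)+\tfrac16\Psi_1^3.
\]
So $p_0(1)=0$ for degree reasons. For $\alpha\in H^2(X)$ we have $p_0(\alpha)=-\alpha\cdot Q$, where $Q=\ch_2+D^2/2$. Hence on $V'_n$
\[
L'_0=-(\ch_3-n)-\tfrac12D\ch_2-\tfrac1{12}D^3+\tfrac12Q\cdot D^{-1}Q=\varepsilon_n+\tfrac{c}{24}.
\]
Putting $t=-1$ in the first formula now gives the second. $\blacksquare$

\begin{exa}
Let $D=k[S]$ for a smooth surface $S\subset X$. Then
\[
c=k\chi(S)+(k^3-k)K_S^2.
\]
For $k=1$ this is the central charge of Lehn's action on the Hilbert schemes of $S$. For general $k$ it is the central charge of $k$ M5-branes on $S$ computed in \cite{ABT}.
\end{exa}

\begin{exa}
Let $X$ be a quintic and $D=kH$. Then $c=5k^3+50k$. For $k=1$, the structure sheaf of a hyperplane section has exponent $-55/24$ in $Z(q)$, so it has $L'_0=0$. This is the leading exponent of the elliptic genus in \cite{GSY}.
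\end{exa}

\section{What to expect in general}\label{sec:expect}

The statements of this section are not proved here. For stable pairs the role of $\cO_x$ is played by $\cO_x[-1]$, and we expect an action with shift $+1$, as found in \cite{RSYZ} for the conifold. For a contraction of curves $X\to X_0$, the exceptional curves should contribute real roots. When \eqref{coprime} fails, we expect an action on BPS cohomology.

By Corollary \ref{cor:character}, the expected bound $\varepsilon_n\ge-c/24$ on the polar terms of $Z(q)$ would follow from $L_0'\ge0$. The S-duality conjecture becomes a statement about the supercharacter of the Virasoro module $V'$. The action of the Virasoro algebra alone implies neither of these.

\appendix

\section{Localization formula in critical cohomology}\label{app}

We prove Theorem \ref{thm:loc}. We construct a smooth map $q:Q\to R$ such that $Q$ is a global critical locus, where the formula is a direct computation. We choose $Q$ so that pullback to its fixed locus is injective in a large range of degrees. We may assume that $F$ is connected. Put $\Gamma=G_\lambda=G'\times\Gm$. Fixed loci are always taken over $F$, and a superscript $w$ denotes the part of weight $w$.

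\subsection{A global critical chart}

We begin with an identity in K-theory. Let $Q\to R$ be any smooth equivariant map, and put $T=T_{Q/\fC}$. Let $S$ be a smooth scheme with an equivariant map to $Q^\lambda$. Let $\Omega$ be the underived pullback of $\Omega_Q$ to $S$, and pull back $\bT$ and $T$ as well. Deformation theory and the Serre duality $\bT^\vee\cong\bT[1]$ give exact sequences on $S$
\[
0\to h^{-1}\bT\to T\to\Omega^\vee\to h^0\bT\to0,\qquad
0\to h^1\bT\to\Omega\to T^\vee\to h^2\bT\to0.
\]
Hence, in the equivariant K-theory of $S$,
\begin{equation}\label{Kclass}
[\bT]=[\Omega^\vee]-[\Omega]-[T]+[T^\vee].
\end{equation}
Taking $S$ to be a point, we see that $\dim(T_xQ)^w-\dim(T_xQ)^{-w}$ is locally constant on $Q^\lambda$.

By Jouanolou's trick there is a $\Gamma$-equivariant affine bundle $\widetilde R\to R$ with $\widetilde R$ affine. To obtain it, blow up the boundary in a projective completion of $R$, so that $R\to\mathbf P^N$ becomes an equivariant affine map. Then pull back the variety of pairs consisting of a point and a hyperplane not containing it. The map $\widetilde R^\lambda\to F$ is also an affine bundle.

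Embed $\widetilde R$ in a representation $U_0$ of $\Gamma$, with ideal $I$. The d-critical structure is an invariant element of $\cO(U_0)/I^2$ whose differential vanishes modulo $I$. Lift it to an invariant function $W_0$. Choose an equivariant map $g:U_0\to U_1$ to a representation whose components generate $I$.

Let $B=\bigoplus B^w$ be a finite-dimensional graded vector space. We let $\Gamma$ act on it through $\Gm$, and we put $K=\prod\GL(B^w)$. On
\[
U_0\times B\times\Sym^2(U_1\oplus B)^*
\]
consider the $\Gamma\times K$-invariant function
\[
W(x,y,\beta)=W_0(x)+\beta\big((g(x),y),(g(x),y)\big).
\]
Its critical scheme contains $\mathcal Z=\widetilde R\times0\times\Sym^2(U_1\oplus B)^*$, and $W$ represents the d-critical structure of $\mathcal Z$. Put $N_x=U_0/T_x\widetilde R$. The Hessian of $W$ at $(x,0,\beta)$ induces a form on the normal space $N_x\oplus B$.

\begin{lmm}\label{lmm:chart}
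We have $\Crit(W)=\mathcal Z$ near $(x,0,\beta)$ if and only if this form is nondegenerate.
\end{lmm}

{\it Proof.} The tangent space of $\Crit(W)$ is the kernel of the Hessian, which gives one direction. Conversely, suppose that the form is nondegenerate. The derivatives of $W$ in the normal directions cut out, near the point, a smooth subscheme $U'$. It contains $\Crit(W)$ and has the same tangent space as $\mathcal Z$. By \cite[Proposition 2.7]{J}, on an embedding of minimal dimension every representative of the d-critical structure gives a critical chart near the point. Hence $\Crit(W)\subset\Crit(W|_{U'})=\mathcal Z$ there. $\blacksquare$

\medskip
Let $U$ be the open set on which $\Crit(W)$ and $\mathcal Z$ coincide, and put $Q=\mathcal Z\cap U$. Then $q:Q\to R$ is smooth, and $(U,W)$ is a global equivariant critical chart for $Q$.

By the constancy noted after \eqref{Kclass}, we can choose $B$ so that
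\[
\dim(N_x\oplus B)^w=\dim(N_x\oplus B)^{-w}
\]
for all $w$ and all $x\in\widetilde R^\lambda$. We can also make all the nonzero $B^w$ as large as we like, including those for which $w$ or $-w$ is a weight of $U_0$.

\subsection{Cohomology of the chart}

\begin{lmm}\label{lmm:LH}
Fix a range of degrees and a bounded equivariant constructible complex $\mathcal K$ on $F$. For $B$ large, in this range,
\[
H^*_{G'\times K}(Q^\lambda,q^*\mathcal K)=\bigoplus_\mathsf{c}\mathsf c\cdot H^*_{G'}(F,\mathcal K),
\]
where $\mathsf c$ runs over the monomials in the classes $c_{2i}(B^0)$ and $c_i(B^w)$ with $w>0$. The same holds with $\Gamma$ in place of $G'$, and after base change on $F$.
\end{lmm}

{\it Proof.} Let $x\in\widetilde R^\lambda$ and put $\mathsf N=N_x\oplus B$. The differential of $g$ embeds $N_x$ in $U_1$. So the form of Lemma \ref{lmm:chart} depends on the $\lambda$-invariant element $\beta$ through an affine surjection onto the $\lambda$-invariant forms on $\mathsf N$. Hence the fibre $Q_x^\lambda$ is an affine bundle over the space of nondegenerate invariant forms. This space is $\GL(\mathsf N)^\lambda/O$, where
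\[
O=\mathrm O(\mathsf N^0)\times\prod_{w>0}\GL(\mathsf N^w).
\]
The space $K\backslash\GL(\mathsf N)^\lambda$ is homotopy equivalent to a product of Stiefel manifolds, whose connectivity tends to infinity with $B$. So in the given range $[Q^\lambda_x/K]$ has the cohomology of $BO$, and the monomials $\mathsf c$ restrict to a basis of it.

Now replace the classifying spaces by finite-dimensional approximations, and let $\pi$ be the resulting smooth map induced by $Q^\lambda\to F$, of relative dimension $k$. The classes $\mathsf c$ and the trace define a map
\[
\pi_!\Q[2k]\to\bigoplus_\mathsf c\Q[\deg\mathsf c].
\]
The stalks of the source are the homology groups of the fibres. So the cone of this map lies in degrees which tend to $-\infty$ as $B$ grows. Apply $R\Hom(-,\mathcal K)$ and use $\pi^!=\pi^*[2k]$. $\blacksquare$

\medskip
Put $\Theta=[T_U]-[T_{Q/\fC}]$, a class in the equivariant K-theory of $Q^\lambda$.

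\begin{lmm}\label{lmm:chern}
For $B$ large, the weight components of $[\bT]$ and of $\Theta-\Theta^\vee$ have the same Chern characters in any given range of degrees.
\end{lmm}

{\it Proof.} On a smooth $S$ as above, the Hessian gives an exact sequence
\[
0\to\Omega^\vee\to T_U\to T_U^\vee\to\Omega\to0.
\]
So by \eqref{Kclass} the two classes agree on $S$. Let $\delta\in H^{2k}_{\Gamma\times K}(Q^\lambda)$ be $\ch_k$ of a weight component of their difference. Then $\delta$ vanishes on every such $S$.

By assumption $[F/\Gamma]$ is a $\Gm^2$-gerbe over a projective scheme $M$. So its cohomology is a polynomial ring over $H^*(M)$ in two first Chern classes. Choose a surjection $\widetilde M\to M$ with $\widetilde M$ smooth and projective. The kernel of $H^i(M)\to H^i(\widetilde M)$ has weights less than $i$ \cite[8.2.5]{De}.

The base change of $Q^\lambda$ to $\widetilde M$ is smooth, so $\delta$ vanishes on it. By Lemma \ref{lmm:LH}, applied before and after the base change, $\delta$ lies in the part of weights less than $2k$. On the other hand, a Chern character is the image of the generator under a morphism of mixed Hodge structures from $\Q(-k)$. Such a morphism is strict, so $\delta=0$. $\blacksquare$

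\subsection{Conclusion}

In the chart there is a restriction map
\[
\rho:(\varphi_W\Q_U)|_{Q^\lambda}\to\varphi_{W|_{U^\lambda}}\Q_{U^\lambda}.
\]
After the twist in (F1), it is a map from $q^*\varphi|_{Q^\lambda}$ to $q^*\varphi_F$.

Consider the first map of \eqref{twomaps} for $Q$. By (F3), its composite with $\rho$ is obtained, up to sign, by applying vanishing cycles to the same map for $\Q_U$. So the composite is multiplication by $\pm\eu(T_U^-)$.

The attracting set of $Q^\lambda$ is smooth over $Y$, and its normal bundle in $q^{-1}(Y)$ restricts to $T_{Q/R}^-$ on $Q^\lambda$. So, by the compatibility with smooth pullback in (F3), the map for $Q$ is $\pm\eu(T^-_{Q/R})$ times the pullback of the map for $R$. Since $[T_{Q/\fC}]=[T_{Q/R}]+[\fg]$, we get
\[
\rho\,q^*\cI_\lambda(x)=\pm\eu(\Theta^-)\,q^*x.
\]
The same argument applies to $\lambda^{-1}$. It also applies to the second map of \eqref{twomaps}, because vanishing cycles commute with Verdier duality. In both cases the positive weights replace the negative ones:
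\[
\rho\,q^*\cI_{\lambda^{-1}}(x)=\pm\eu(\Theta^+)\,q^*x,\qquad
\rho\,q^*\cJ_\lambda(x)=\pm\eu(\Theta^+)\,q^*x.
\]
The signs are constant, since $Q^\lambda$ is connected. These Euler classes are invertible Laurent series in $t^{-1}$. Therefore
\[
q^*(\cJ_\lambda^{-1}\cI_\lambda x)=\pm\frac{\eu(\Theta^-)}{\eu(\Theta^+)}\,q^*x,\qquad
q^*(\cJ_\lambda^{-1}\cI_{\lambda^{-1}}x)=\pm q^*x.
\]

The negative part of $\Theta-\Theta^\vee$ is $\Theta^--(\Theta^+)^\vee$. So by Lemma \ref{lmm:chern} the ratio of Euler classes is $\pm\eu(\bT^-)$, up to any given order in $t^{-1}$. By Lemma \ref{lmm:LH} we may remove $q^*$ up to the same order. One choice of the signs occurs for arbitrarily large $B$. With this choice the two formulas of Theorem \ref{thm:loc} hold to all orders. $\blacksquare$

\end{document}
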